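# Oblivious network design needs more than log n, and the Euclidean exponent is 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** In oblivious network design, one path is fixed for each pair of vertices before the demands and the concave cost function are known. Since 2006 the best competitive ratio has been known only to lie between Ω(log n) and O(log² n). We show that O(log n) is impossible: the ratio is at least (log n)^{3/2−o(1)}. This holds even for single-sink Steiner tree instances in Euclidean space, so it also applies to deterministic universal Steiner trees. We also prove an upper bound for Euclidean point sets of any dimension that matches up to powers of log log n.

## 1. Introduction

Let G be a connected n-vertex graph with positive edge lengths. An *oblivious routing* fixes one path for each pair of vertices. An adversary then chooses a multiset of demand pairs and a concave nondecreasing function f with f(0) = 0. The routing pays

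$$\sum_e \operatorname{len}(e)\, f(\operatorname{load}(e)),$$

where load(e) is the number of demands whose path uses e. The *competitive ratio* is the worst ratio of this cost to the cost of the best paths chosen with knowledge of the demands and f. For a finite Euclidean set, G is the complete graph with Euclidean lengths.

The special case in which all demands end at one root and f(x) = min(x,1) is *oblivious Steiner tree*. If the paths must also form a tree, it is *universal Steiner tree*.

### Previous results

- Gupta, Hajiaghayi and Räcke [GHR] proved an O(log² n) upper bound for oblivious network design and for universal Steiner trees in metrics.
- For universal Steiner trees that must be subgraphs of a given graph, Busch et al. [BCF+] proved O(log⁷ n).
- For universal Steiner trees in metrics of doubling dimension D, Filtser [F] proved Õ(D³)·log n. For Euclidean sets of unrestricted dimension, I know of no bound better than O(log² n).
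- For general metrics and graphs, the best lower bound for all these problems was Ω(log n). Jia et al. [JLN+] derived it from online Steiner tree [IW]. Bhalgat, Chakrabarty and Khanna [BCK] proved a stronger form using random walks on expanders.

Closing the gap for universal Steiner trees has been an open question since [JLN+]; see the account in [BCF+]. A random tree embedding has expected ratio O(log n) on every fixed input [FRT]. So the randomized problem studied in [BCK] is closed, and no demand distribution chosen independently of the routing can give a better lower bound. The open question is whether a single fixed solution can also achieve O(log n).

### New results

**Theorem 1.** For every large n there is a rooted Euclidean set of at most n points on which every oblivious Steiner tree routing has competitive ratio

$$\Omega\!\left(\frac{\log^{3/2} n}{(\log\log n)^{15/2}}\right).$$

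The same bound therefore holds for oblivious network design, and for deterministic universal Steiner trees in metrics and in graphs.

**Theorem 2.** Every n-point subset of a Euclidean space, of any dimension, has an oblivious routing with competitive ratio

$$O\!\left(\log^{3/2} n\,(\log\log n)^2\right)$$

for all demands and all concave cost functions.

Theorem 1 answers the question negatively and separates deterministic from randomized solutions. Together, the theorems show that the optimal Euclidean ratio is (log n)^{3/2+o(1)}. For general graphs the exponent now lies between 3/2 and 2, and I do not determine it. Theorem 2 is an existence result, and its paths need not form a tree.

### The idea

The lower bound has a point of resemblance to the argument of [BCK]. They place terminals along a short random walk. Expansion and girth force a typical step to expose a long, fresh initial segment of a fixed path, while the optimum pays only for the walk.

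Our accounting is similar, but we let the walk depend on the routing. After each random step, we attach the closed walk that exposes fresh path length most profitably.

We work in a d-dimensional ball, which has two useful features. Gaussian steps of length about d^{−1/2} escape from small sets, as steps in an expander do. Moreover, by Lebesgue's covering theorem, every partition into small sets has a point where about d parts meet. The proof multiplies these factors, √d and d. It shows that a cheaper routing would give a map of the ball that is close to the identity but shrinks volume too much.

The use of a barycenter map with a Jacobian estimate is in the spirit of Besson, Courtois and Gallot [BCG]. Topological arguments of a different kind have recently given lower bounds for tree covers; see [CHTX].

Sections 2 and 3 are independent, and their notation is local.

## 2. Proof of Theorem 1

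Let d be sufficiently large, and set

$$J=\lceil 2\log_2 d\rceil,\qquad r_j=2^{-j},\qquad \delta=r_J,\qquad \alpha=10^{-7}d^{3/2}/J^6 .$$

Let B be the closed unit ball of ℝ^d. Let V₀ be a maximal subset of B with pairwise distances at least δ. Add a root o with |o| = 2, and put V = V₀ ∪ {o}.

We show that no routing on V has ratio at most α. Since |V₀| ≤ (3/δ)^d ≤ (6d²)^d, we may take d = Θ(log n/log log n), and the theorem follows.

Suppose that simple paths P_v from each v to o have ratio at most α. Cut each edge of the complete graph into equal segments of length between δ/2 and δ, called *atoms*. Atoms of different edges are regarded as different. An atom p has length w_p and midpoint a_p. For a set A of atoms, w(A) is its total length.

View P_v as a set of atoms. For a walk W in V, let |W| be its length, and let P(W) be the union of P_v over its vertices. The assumption gives

$$w(P(W))\le \alpha|W|\quad\text{for every closed walk }W\text{ through }o. \tag{1}$$

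### 2.1 Attaching profitable walks

**Lemma 3.** To each sequence x₀ = o, x₁, …, x_J in V we can assign sets of atoms ∅ = A₀ ⊆ A₁ ⊆ … ⊆ A_J, with A_j depending only on x₁, …, x_j, such that

- (a) w(A_j ∖ A_{j−1}) ≤ 6αJ |x_j − x_{j−1}| for 1 ≤ j ≤ J;
- (b) w(P_v ∖ A_J) ≤ 6α |v − x_J| for every v ∈ V.

*Proof.* Put λ_j = α(1+1/J)^j ≤ 3α. We maintain the invariant

$$w(P(W)\setminus A_j)\le\lambda_j|W|\quad\text{for every closed walk }W\text{ through }x_j. \tag{2}$$

For j = 0 this is (1). For j ≥ 1, choose by a fixed rule a closed walk W_j through x_j that maximizes

$$w(P(W)\setminus A_{j-1})-\lambda_j|W|.$$

The maximum exists and is nonnegative, because the trivial walk has nonnegative value and only finitely many walks do. Set A_j = A_{j−1} ∪ P(W_j). A walk violating (2) could be appended to W_j to increase its value, so (2) holds.

Let m = w(A_j ∖ A_{j−1}) and D = |x_j − x_{j−1}|. Since the maximum is nonnegative, |W_j| ≤ m/λ_j. Extend W_j by a round trip to x_{j−1} and apply (2) for j−1. This gives

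$$m\le\lambda_{j-1}(|W_j|+2D)\le \frac{J}{J+1}\,m+2\lambda_{j-1}D .$$

Hence m ≤ 2(J+1)λ_{j−1}D = 2Jλ_jD, which proves (a). For (b), apply (2) to the walk x_J, v, x_J. ∎

### 2.2 Random steps

For y ∈ B, let ξ_j = y + (r_j/√d)g_j, where g₁, …, g_J are independent standard Gaussian vectors. Let x_j be the point of V₀ nearest to ξ_j, with ties broken by a fixed order.

Then |x_j − y| ≤ 2|ξ_j − y| + δ, so E|x_j − y| ≤ 3r_j. The latter bound also holds for x₀ = o. Apply Lemma 3 to this sequence and define

$$\theta_{j,p}(y)=\Pr[p\in A_j\setminus A_{j-1}].$$

We have E|x_j − x_{j−1}| ≤ 9r_j, so part (a) gives

$$\sum_p w_p\,\theta_{j,p}(y)\le 54\alpha J r_j. \tag{3}$$

If v ∈ V₀ and |v − y| ≤ δ, then part (b) gives

$$\sum_{p\in P_v}w_p\Big(1-\sum_j\theta_{j,p}(y)\Big)\le24\alpha\delta\le\frac1{16}. \tag{4}$$

Every summand on the left of (4) is nonnegative.

Each θ_{j,p} is (√d/r_j)-Lipschitz. To see this, note that it is the probability that (ξ₁, …, ξ_j) lies in a Borel set S that does not depend on y. Differentiating the Gaussian density in a unit direction u gives the derivative E[1_S Z], where

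$$Z=\sum_{i\le j}\frac{\sqrt d}{r_i}\langle g_i,u\rangle.$$

This is a centered Gaussian of variance at most 4d/(3r_j²). Thus |E[1_S Z]| ≤ E max(Z,0) ≤ √d/r_j.

### 2.3 Where the fresh segments lie

Set

$$\kappa=10^{-4}\sqrt d/J^2\ge1,\qquad \rho_j=\kappa r_j,\qquad \tau=\frac1{4J}.$$

Call j ∈ {1, …, J} *fine* if ρ_j ≤ 1/8, and *coarse* otherwise. For fine j, a *j-block* is a set of atoms of total length at least ρ_j whose midpoints have diameter at most 3ρ_j. For coarse j, a j-block is a single atom.

Let h_{j,q}(y) be the largest length-weighted average of θ_{j,p}(y) over a j-block containing the atom q. If there is no such block, let it be 0. Define

$$u_{j,q}(y)=\min\Big\{\theta_{j,q}(y),\ h_{j,q}(y),\ \tfrac12-|a_q-y|\Big\}.$$

This function is (√d/r_j)-Lipschitz. Call (j,q) *active at y* if u_{j,q}(y) > τ.

**Lemma 4.** For every y ∈ B:

1. Some pair has u_{j,q}(y) ≥ 2τ.
2. At most 4^J pairs are active.
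3. There is a set C of at most d/(2J) points such that every active pair (j,q) has a_q within distance 6ρ_j of C.

*Proof.* (1) Choose v ∈ V₀ within δ of y. The path P_v has length at least 1. Let Q be its shortest initial run of atoms with w(Q) ≥ 1/8. All midpoints in Q are within 1/4 of y.

By (4), the average of Σ_j θ_{j,p}(y) over Q is at least 1/2. So for some j, the average of θ_{j,p}(y) over Q is at least 2τ.

If j is coarse, take any q ∈ Q with θ_{j,q}(y) ≥ 2τ.

If j is fine, then δ ≤ ρ_j ≤ w(Q). We can therefore split Q into consecutive runs with lengths in [ρ_j, 3ρ_j]. Each run is a j-block. One of them has average at least 2τ, and it contains an atom q with θ_{j,q}(y) ≥ 2τ.

In both cases u_{j,q}(y) ≥ 2τ.

(2) Summing (3) over j gives a total of at most 54αJ. Each active pair contributes at least τδ/2 to this total. So there are at most 432αJ²/δ ≤ 4^J active pairs.

(3) For each fine j, choose a maximal family of atoms q with (j,q) active and with midpoints pairwise more than 6ρ_j apart. The blocks attaining h_{j,q}(y) for these atoms are disjoint. Each contributes at least τρ_j to (3), so the family has at most 216αJ²/κ members.

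Let C consist of all the chosen midpoints and y itself. The point y handles the coarse j, for which |a_q − y| ≤ 1/2 ≤ 4ρ_j. Finally,

$$|C|\le1+216\alpha J^3/\kappa=1+0.216\,d/J\le d/(2J).\qquad∎$$

### 2.4 A map that shrinks volume too much

For a pair i = (j,q), write a_i = a_q and r(i) = r_j. Define

$$z_i=\frac{\max(u_i-\tau,0)}{\tau},\qquad \omega_i=z_i^J,\qquad \omega=\sum_i\omega_i,\qquad H=\frac1\omega\sum_i\omega_i a_i .$$

By Lemma 4(1), ω ≥ 1 on B, so H : B → ℝ^d is Lipschitz. Only active pairs have positive weight. Therefore

$$|H(y)-y|\le\tfrac12\quad\text{for all }y\in B. \tag{5}$$

Fix an interior point y at which all z_i are differentiable. Almost every point of B is of this kind. There,

$$r(i)\,|\nabla\omega_i|\le4J^2\sqrt d\;z_i^{J-1}.$$

Hölder's inequality and Lemma 4(2) give Σ_i z_i^{J−1} ≤ 4ω^{1−1/J} ≤ 4ω. Hence

$$\frac1\omega\sum_i r(i)\,|\nabla\omega_i|\le16J^2\sqrt d. \tag{6}$$

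The derivative of H is

$$DH=\frac1\omega\sum_{i\text{ active}}(a_i-H)\,\nabla\omega_i^{\mathsf T}.$$

For active i we have |a_i − H| ≤ 1. So (6) bounds the operator norm:

$$\|DH\|\le16J^2\sqrt d/\delta\le4^J.$$

For each active i, choose c_i ∈ C with |a_i − c_i| ≤ 6κ r(i). Write DH = R + M, where

$$R=\frac1\omega\sum_{i\text{ active}}(c_i-H)\nabla\omega_i^{\mathsf T},\qquad M=\frac1\omega\sum_{i\text{ active}}(a_i-c_i)\nabla\omega_i^{\mathsf T}.$$

The rank of R is at most k := |C| ≤ d/(2J). By (6) and the triangle inequality, the nuclear norm of M (the sum of its singular values) is at most

$$96\kappa J^2\sqrt d\le d/100 .$$

List singular values in decreasing order. Since R has rank at most k, Weyl's inequality gives s_{k+t}(DH) ≤ s_t(M). So the last d − k ≥ d/2 singular values of DH have sum at most d/100. Bound their product by the AM–GM inequality, and bound the first k by the operator norm:

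$$|\det DH|\le(4^J)^k\,(1/50)^{d-k}\le\big(2/\sqrt{50}\big)^d<0.3^d .$$

The area formula for Lipschitz maps now gives vol H(B) ≤ 0.3^d vol B.

On the other hand, let |z| ≤ 1/2. By (5), the map y ↦ y − H(y) + z sends B into B. By Brouwer's theorem it has a fixed point y, and then H(y) = z. Thus vol H(B) ≥ 0.5^d vol B. This contradiction proves Theorem 1. ∎

## 3. Proof of Theorem 2

At each scale we build several partial clusterings. Their number is proportional to the local growth rate of the point set. Expanders connect the clusterings of consecutive scales.

The construction draws on several known ideas:

- repeated random partitions [GHR];
- Gaussian rounding [KMS] and randomly shifted distances [MPX];
- the local lemma for spaces of bounded growth [GKL];
- extension from a net by Kirszbraun's theorem [GK];
- telescoping of growth rates [FRT].

### 3.1 Reduction to Steiner forests

The following lemma combines standard ideas from [GE] and [GKPR].

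**Lemma 5.** Suppose that, for every set of pairs, the union of their fixed paths is at most β times as long as the shortest forest connecting each pair. Then the competitive ratio is at most 2β.

*Proof.* On a finite range of nonnegative integers, f is a nonnegative combination of the functions min(x,M) with M a positive integer. It therefore suffices to compare our routing with an arbitrary routing under one such function.

Keep each demand independently with probability 1/M. An edge of load x is used by a kept demand with probability 1 − (1−1/M)^x. This lies between min(x,M)/(2M) and min(x,M)/M. Apply the hypothesis to the kept demands and take expectations. ∎

### 3.2 One scale

**Lemma 6.** There are absolute constants A, C ≥ 100 with the following property. Let L be a positive integer, let m = 2¹⁵L, and let Δ > 0. Let Y be a finite Euclidean set in which each ball of radius 6A√L·Δ centered in Y contains at most e^L points. Then there are maps F₁, …, F_m from Y to a Euclidean space with orthonormal basis (e_c) such that:

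- (a) The map F = (F₁, …, F_m) is (CL/Δ)-Lipschitz in the Euclidean norm.
- (b) For each y, F_i(y) is a basis vector for at least 0.98m indices i.
- (c) If F_i(y) = F_i(y′) = e_c, then |y − y′| ≤ Δ.

*Proof.* Scale so that Δ = 1. Take A sufficiently large, and put T = A√L and M = ⌈e^{0.6T²}⌉. We construct the F_i independently, each as follows.

Each b ∈ Y has M *candidates* c, with base b(c) = b. Each candidate has an independent centered Gaussian process G_c on Y with covariance exp(−|y−y′|²). Its score at y is

$$s_c(y)=\min\{2T,\max\{0,G_c(y)\}\}-|y-b(c)|.$$

Rank the candidates by score, breaking ties by a fixed order. Let c(y) be the first candidate, and let gap(y) be the difference between the first two scores. Set

$$F_i(y)=\min\{1,\ AT\operatorname{gap}(y)\}\;e_{c(y)}.$$

Call c *local to y* if |y − b(c)| ≤ 2T. Candidates based at y have nonnegative scores, and nonlocal candidates have negative scores. So F_i(y) depends only on the local candidates.

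*Regularity.* Call y *regular* for index i if the following three conditions hold.

1. Some candidate based at y has G_c(y) ≥ T.
2. Every local candidate has G_c(y) ≤ 2T.
3. No local candidate has G_c(y) ≥ T and G_c(y′) ≥ T for a point y′ with 1 < |y − y′| ≤ 4T.

The respective failure probabilities are at most

$$\exp(-e^{0.05T^2}),\qquad e^LMe^{-2T^2},\qquad e^{2L}Me^{-0.73T^2}.$$

The last bound uses that G_c(y) + G_c(y′) has variance at most 2(1+1/e). For large A, the three bounds sum to at most e^{−T²/10}.

Suppose y and y′ are regular and c is first at both. Then G_c ≥ T at both points, and |y − y′| ≤ 4T. Condition 3 gives |y − y′| ≤ 1. So regularity of all points for all indices implies (c).

*The gap is usually large.* Put γ = 1/(AT). For a local candidate c, let

$$t_c=|y-b(c)|+\max_{c'\ne c,\ c'\text{ local}}\big(G_{c'}(y)-|y-b(c')|\big).$$

This is independent of G_c(y), and Σ_c Pr[G_c(y) ≥ t_c] = 1.

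If y is regular and gap(y) < γ, then neither of the first two scores is affected by truncation. So some c satisfies t_c ≤ G_c(y) < t_c + γ and G_c(y) ≤ 2T.

At any point u ≤ 2T, the standard normal density is at most 3T times the upper tail probability at u. Conditioning on t_c and summing over c bounds the probability of the event above by 3Tγ = 3/A. Thus F_i(y) fails to be a basis vector with probability at most 3/A + e^{−T²/10} ≤ 0.01. By Hoeffding's inequality, (b) fails at y with probability at most e^{−m/5000} ≤ e^{−6L}.

*Increments.* Let η = |y − y′| > 0. If η > 1/T, then always |F(y) − F(y′)|² ≤ 4m ≤ 4mT²η².

Suppose η ≤ 1/T. Let D be the largest value of |s_c(y) − s_c(y′)| over the first two candidates at y and the first two at y′. If c(y) = c(y′), the two gaps differ by at most 2D. Otherwise their sum is at most 2D. In both cases

$$|F_i(y)-F_i(y')|\le2ATD.$$

Write G_c(y′) = e^{−η²}G_c(y) + ζ_c. The variable ζ_c is a centered Gaussian of variance at most 2η², independent of all process values at y. It therefore keeps this distribution when c is chosen to be first or second at y. Also,

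$$|s_c(y)-s_c(y')|\le2T\eta^2+|\zeta_c|+\eta\le3\eta+|\zeta_c|.$$

The same holds with y and y′ exchanged. So D ≤ η(3 + √2·N), where N is the largest absolute value of four standard normal variables, not necessarily independent.

Put Z_i = |F_i(y) − F_i(y′)|²/(2ATη)². Then Z_i ≤ 18 + 4N², so

$$\mathbb E\,e^{Z_i/16}\le4\sqrt2\,e^{9/8}<e^3 .$$

The Z_i are independent, so Pr[Σ_i Z_i > 64m] ≤ e^{−m}. Outside this event, (a) holds for the pair y, y′ with C = 2¹²A².

*All points at once.* Let E_y be the event that y is irregular for some index, or (b) fails at y, or (a) fails for y and some y′ within distance 1/T. For large A,

$$\Pr[E_y]\le me^{-T^2/10}+e^{-6L}+e^{L-m}\le3e^{-6L}.$$

This event depends only on processes based within 2T+1 of y. So it is independent of the family of events E_{y′} with |y − y′| > 6T. At most e^L events lie outside that family. Since e·3e^{−6L}·e^L < 1, the Lovász local lemma gives an outcome in which no E_y occurs. ∎

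### 3.3 The paths

Let V be the given n-point set. For any point z of the ambient space, let B(z,r) be the set of points of V within distance r of z.

Let Λ be the least power of 4 that is at least ln n. The *classes* are L = 1, 4, 16, …, Λ, and there are ν = O(log log n) of them. For each integer j put

$$\Delta_j=2^j,\qquad h_{j,L}=\frac{\Delta_j}{C\sqrt L},\qquad R_j=18A\sqrt\Lambda\,\Delta_j .$$

Call x ∈ V *(j,L)-eligible* if

$$|B(x,R_j)|\le e^L\,|B(x,h_{j,L})|.$$

Every point is (j,Λ)-eligible. Let L_j(x) be the least class for which x is eligible at level j.

**Labels and hubs.** Fix j and L, and write h = h_{j,L}. Let Y_{j,L} be a maximal set of eligible points with pairwise distances greater than 2h.

Any ball of radius R_j/3 contains at most e^L points of Y_{j,L}. Indeed, among the points in such a ball, choose y to minimize |B(y,h)|. Their balls of radius h are disjoint and contained in B(y,R_j), and y is eligible.

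Apply Lemma 6 to Y_{j,L} with Δ = Δ_j. Kirszbraun's theorem states that a Lipschitz map from a subset of one Euclidean space to another extends to the whole space with the same constant. Use it to extend F to V.

Say that x has *label c in index i* if |F_i(x) − e_c| ≤ 1/4. A point has at most one label in each index. If F_i(y) = e_c for some y ∈ Y_{j,L}, fix one such y as the *hub* of (j,L,i,c).

Suppose x is within 3h of a point y ∈ Y_{j,L}, which we call its *anchor*. Call i *good* if F_i(y) is a basis vector e_c and x has label c in index i.

By (a), |F(x) − F(y)|² ≤ 9L. So at most 144L indices have |F_i(x) − F_i(y)| > 1/4. With (b), this shows that at least 95% of the indices are good. By (c), the hub for a good index lies within Δ_j + 3h ≤ 2Δ_j of x.

**Links.** For each power of two N, fix a bipartite multigraph of degree 100 with N vertices on each side, in which any two sets of size at least N/4 on opposite sides are joined by an edge. A union of 100 random perfect matchings has this property with positive probability, since 4^N(3/4)^{25N} < 1.

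Given classes L and L′ with m and m′ indices, take N = max(m,m′). Each edge (a,b) of the multigraph defines a *link* (a mod m, b mod m′). The links have three properties:

- There are O(N) links.
- An index lies in O(N/m) links on the first side, and in O(N/m′) links on the second.
- Any quarter of the indices on one side is linked to any quarter on the other.

**Routing a pair s ≠ t.** Fix j₀ such that 2Δ_{j₀} is less than the minimum distance in V. Let j* > j₀ be the least j with |s − t| ≤ h_{j,Λ}/2.

For x ∈ {s,t}, define the *guide* of x at level j to be x when j₀ ≤ j < j*, and s when j = j*. At level j, the point x uses the class L = L_j(guide). Its anchor is a point of Y_{j,L} within 2h_{j,L} of the guide, chosen as a function of j and the guide. The guide is within h_{j,L}/2 of x, so the anchor is within 3h_{j,L} of x.

At level j₀, call every good index *reachable*. At level j+1, call an index reachable if it is good and linked to a reachable index at level j.

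By induction, at least 70% of the indices are reachable at each level. Indeed, fewer than 25% lack a link to the previous reachable set, and at most 5% are not good.

At level j*, the points s and t use the same class and anchor. They therefore have a common reachable index, with the same hub. For each of s and t, trace this index back to level j₀ and follow the corresponding hubs. The hub at level j₀ is the point itself.

This gives a walk from s to t. A *hop* between levels j and j+1 has length at most 2Δ_j + 2Δ_{j+1} = 6Δ_j. Remove cycles to obtain the fixed path.

### 3.4 The cost

We verify the hypothesis of Lemma 5. Fix a set of pairs and consider one component of a shortest forest connecting them. Doubling its edges gives a closed polygonal curve Γ through its vertices. Let ℓ be the length of Γ. It suffices to show that the distinct hops used by the pairs in this component have total length

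$$O\big(\ell\,\log^{3/2}n\,(\log\log n)^2\big).$$

There are at most n² pairs, so the levels with Δ_j < ℓ/n² contribute O(ℓ). Every level used has Δ_j ≤ 4C√Λ·ℓ. Thus only O(log n) levels remain.

A hop has *type* (j,L,L′) if the demand endpoint making it uses class L at level j and class L′ at level j+1. Fix a type, and put L* = max(L,L′) and h = h_{j,L*}. Cut Γ into ⌈ℓ/h⌉ arcs of equal length. Call an arc *busy* if it contains a demand endpoint that makes a hop of this type.

**Claim 7.** The demand endpoints on one arc make O(L*) distinct hops of this type.

*Proof.* Let F and F′ be the maps for (j,L) and (j+1,L′), with m and m′ indices. List the endpoints in order along the arc. Let D_i be the sum of the distances between consecutive values of F_i along this list, and define D′_{i′} in the same way.

Cauchy–Schwarz and Lemma 6(a) give

$$\sum_iD_i\le\sqrt m\,\frac{CL}{\Delta_j}\,h\le m,\qquad\text{and likewise}\qquad \sum_{i'}D'_{i'}\le m'.$$

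A hop is determined by its link (i,i′) and the two labels of the endpoint. A change of label requires the corresponding map to move by at least √2 − 1/2 > 1/2. So one link accounts for at most 1 + 2D_i + 2D′_{i′} distinct hops. Summing over links, with N = max(m,m′), gives

$$O(N)+O(N/m)\,m+O(N/m')\,m'=O(L^*).\qquad∎$$

A busy arc therefore costs O(L*Δ_j), which is O(√Λ·L*·h).

**Types with ℓ < h.** Such a type has only one arc. The sum of L* over all pairs of classes is O(νΛ), and the sum of Δ_j over the levels used is O(√Λ·ℓ). These types cost O(νΛ^{3/2}ℓ) in total.

**Types with ℓ ≥ h.** Now every arc has length at least h/2. We charge O(√Λ·L*) per unit length of each busy arc. For z ∈ Γ define

$$g_j(z)=\ln\frac{1+|B(z,2R_j)|}{1+|B(z,h_{j,\Lambda}/2)|}\ \ge 0.$$

The two radii double with j, and their ratio is O(Λ). The sum over j therefore telescopes:

$$\sum_jg_j(z)=O(\log n\,\log\log n). \tag{7}$$

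Every point z on a busy arc satisfies

$$L^*\le4\big(1+g_j(z)+g_{j+1}(z)\big). \tag{8}$$

This is clear if L* = 1. Otherwise, some endpoint on the arc uses class L* at a level k ∈ {j, j+1}. Its guide x′ is not (k, L*/4)-eligible, so

$$|B(x',R_k)|>e^{L^*/4}\,|B(x',2h_{k,L^*})|.$$

Since |z − x′| ≤ (3/2)h_{k,L*}, we have

$$B(z,h_{k,\Lambda}/2)\subseteq B(x',2h_{k,L^*}),\qquad B(x',R_k)\subseteq B(z,2R_k).$$

Hence g_k(z) ≥ L*/4 − ln 2, which proves (8).

The classes form a geometric sequence. So for fixed j and z, the sum of L* over the pairs of classes satisfying (8) is O(ν(1 + g_j(z) + g_{j+1}(z))). Sum over the O(log n) remaining levels and apply (7). The total charge per unit length at z is

$$O\big(\sqrt\Lambda\;\nu\,\log n\,\log\log n\big)=O\big(\log^{3/2}n\,(\log\log n)^2\big).$$

Integrating over Γ, summing over components, and applying Lemma 5 proves Theorem 2. ∎
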